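\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{subsection}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Cp}{\mathsf{C}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Folded dimers and the arc loop ensemble}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the arcs obtained by folding a uniform dimer configuration of the square lattice along a line of symmetry converge to the arc loop ensemble, a family of boundary-touching level lines of the Gaussian free field. This was conjectured by Berestycki, Lis and Qian. The convergence holds arc by arc in the uniform metric, for Temperleyan approximations of any symmetric Jordan domain and for the whole plane. The proof uses the Desnanot-Jacobi identity, which also underlies Jenne's double-dimer condensation, to find the conditional law of the node at which a partly explored arc ends.
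\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finite subgraph of $\Z^2\subset\mathbb{C}$ that is symmetric about the real axis, and let $M$ be a uniformly random dimer configuration (perfect matching) of $G$. Discard the dimers on the axis and reflect those below it into the upper half-plane. The result is a double-dimer configuration in the sense of Kenyon and Wilson \cite{KW}, whose {\em nodes} are the vertices of the axis that were matched vertically. It consists of doubled edges, loops, and paths that join the nodes in pairs. We call these paths {\em arcs}. Berestycki, Lis and Qian \cite{BLQ} conjectured that the arcs of the folded dimer model converge to the {\em arc loop ensemble} (ALE). In this paper we prove their conjecture.

We first describe the graphs. Let $\Omega$ be a bounded Jordan domain, symmetric about the axis, with $\Omega\cap\R=(a_-,a_+)$. Let $\Pi_n$ be a closed polygon bounded by a symmetric simple cycle of $2\Z^2$, such that $n^{-1}\partial\Pi_n\to\partial\Omega$ uniformly as curves. The {\em Temperleyan graph} $G_n$ is the subgraph of $\Z^2$ induced by $\Pi_n$, with its leftmost vertex on the axis (the {\em root}) deleted.

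Next we describe the limit. Let $D$ be a Jordan domain with a marked boundary arc, its {\em base}. Run an $\mathrm{SLE}_4(-1)$ from one end of the base to the other, with force point next to the starting point on the side of the base. This is a continuous simple curve. It meets $\partial D$ in a Cantor subset of the base, which almost surely misses any given interior point of the base \cite{WW}. Its excursions away from the base are the arcs of the first generation. Each of them cuts off a Jordan domain, its {\em pocket}, whose base is a part of the base of $D$. Repeating the construction independently in every pocket gives the arcs of the second generation, and so on. The collection of all these arcs is $\mathrm{ALE}(D)$.

The ALE of the half-plane $\HH$ is obtained by running an $\mathrm{SLE}_4(-1;-1)$ between any two boundary points and filling the pockets on both sides in the same way. Its union is the two-valued set $\mathbb{A}_{-\lambda,\lambda}$ of the Gaussian free field. In a bounded Jordan domain, only finitely many arcs exceed any given diameter. See \cite{ASW, AS, QW} for these facts.

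Two collections of curves are {\em $\eps$-close} if there is a partial matching between them that includes every curve of diameter greater than $\eps$, and in which matched curves are within uniform distance $\eps$ up to parametrization. We use the resulting topology.

\begin{thm}\label{thm:main}
The arcs of the folded dimer model on $G_n$, rescaled by $1/n$, converge in law to $\mathrm{ALE}(\Omega\cap\HH)$ with base $[a_-,a_+]$.
\end{thm}

\begin{cor}\label{cor:plane}
The arcs obtained by folding the uniform dimer model on $\Z^2$, rescaled by $1/n$, converge in law to the ALE of $\HH$. Here the matching is required to include only the arcs of diameter greater than $\eps$ that meet $B(0,1/\eps)$.
\end{cor}

\subsection{Earlier work}

The closest result is due to Lis, Rey and Ryan \cite{LRR}. They showed that certain statistics of the arcs of the folded model converge to the corresponding statistics of the ALE. Their work gave evidence for the conjecture but left open the convergence of the arcs themselves.

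For the loops of two independent dimer configurations, topological observables were analyzed by Kenyon \cite{K14}, Dub\'edat \cite{Dub}, and Basok and Chelkak \cite{BC}. Recent preprints establish convergence of those loops to $\mathrm{CLE}_4$ in the half-plane \cite{OAI} and, up to a diffeomorphism, in the Aztec diamond \cite{Li}. We do not use these results. Arcs raise a different question, because the nodes are random and dense. One must decide which of the many approaches of a path to the axis is the one at which it ends.

Berestycki, Lis and Qian make a companion conjecture for two independent monomer-dimer configurations with a free boundary. We do not treat that model.

\subsection{Proof of Theorem~\ref{thm:main}}

\subsubsection{Background}
The algebraic input is the following identity. Subscripts denote deleted rows and superscripts denote deleted columns.

\begin{thm}[Desnanot-Jacobi identity]\label{thm:DJ}
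For a square matrix $A$, rows $i<j$ and columns $k<l$,
\[\det A\,\det A_{i,j}^{k,l}=\det A_i^k\,\det A_j^l-\det A_i^l\,\det A_j^k.\]
\end{thm}

Kuo \cite{Kuo} found a version of this identity for dimers. Jenne \cite{Jenne} found one for double-dimers. Her key step was to allow nodes of arbitrary colors, so that the minors describe the same model with the status of a few nodes changed.

We apply the Desnanot-Jacobi identity to the tip of a growing arc. The tip is a node whose color changes at every step, and it can be assigned to either half of the unfolded graph. Theorem~\ref{thm:DJ} compares the two assignments, whatever the shape of the unexplored region. It shows that the derivative of a connection probability is a product of two discrete holomorphic functions. Russkikh \cite{Rus} used such a factorization for the mean double-dimer height in polygonal domains.

\subsubsection{Our approach}\label{sec:approach}
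A point is {\em under} an arc $\alpha$ if it is enclosed by $\alpha\cup\bar\alpha$, and $\alpha$ {\em covers} the real points under it. An arc has {\em generation} $m$ if it lies under exactly $m-1$ others. Let $\Omega_n$ be the open $\frac12$-neighborhood of $\Pi_n$ in the maximum norm.

We reveal $M$ one dimer at a time. Walk along the axis from left to right, revealing the dimer at each vertex. On meeting a node, follow its arc until it returns to the axis, and continue from there. This finds the first generation. Then do the same along the base of each arc found, and so on. Let $\mathcal{F}_t$ be the information after $t$ steps. Let $\Gamma_t$ be the union of $\partial\Omega_n$, the route walked so far, and its mirror image. This set is connected.

Suppose that at time $t$ an arc $\alpha$ has been partly traced. Define
\[q_t(z)=\Pr(z\text{ is under }\alpha\mid\mathcal{F}_t).\]
For real $z$ ahead of the first node of $\alpha$, this is the probability that its partner lies beyond $z$. Let $u_t(z)$ be the probability that Brownian motion from $z$ first hits $\Gamma_t$ on the right side of the traced part of $\alpha$, or on the mirror image of that side.

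\begin{thm}\label{thm:partner}
Fix $m$, and let $t$ range over the times at which an arc of generation at most $m$ is partly traced. Then
\[\lim_{n\to\infty}\int_{a_-}^{a_+}\E\max_t|q_t(nx)-u_t(nx)|\,dx=0.\]
\end{thm}

The two holomorphic factors satisfy no usable boundary condition on $\Gamma_t$, and we never identify them. The factorization is used only to show that $q_t$ is nearly harmonic. We find the boundary values of $q_t$ by showing that the rest of $\alpha$ avoids most of $\Gamma_t$. Theorem~\ref{thm:main} then follows by the martingale method of \cite{LSW, SS}, together with a criterion of Sheffield and Sun \cite{ShSun}.

\subsection{Organization of paper}
Section~\ref{sec:two} proves Theorem~\ref{thm:partner}. Section~\ref{sec:three} deduces Theorem~\ref{thm:main} and Corollary~\ref{cor:plane}.

The letters $c,C$ denote positive constants, and ``with high probability'' means with probability tending to $1$. We often use Beurling's estimate: a Brownian motion or simple random walk crosses an annulus of radii $r<R$, while avoiding a given connected set that also crosses it, with probability at most $C(r/R)^{1/2}$. For this and for standard facts on Loewner chains, see \cite{Lawler, LSW}.

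\section{Proof of Theorem~\ref{thm:partner}}\label{sec:two}

Throughout this section $m$ is fixed, $t$ is as in Theorem~\ref{thm:partner}, $G=G_n$, and $d(z)=\dist(z,\partial\Omega_n)$. We write $Z(H)$ for the number of dimer configurations of a graph $H$.

\subsection{Heights and Kasteleyn matrices}

Let $\omega$ be the folded configuration. Label each of its edges {\em upper} or {\em lower} according to the half-plane it came from. The labels alternate along every loop and arc, and exchanging them along one loop or arc gives another dimer configuration.

Define $h$ on the faces of $\Z^2$ as follows. It vanishes outside $G$, and it increases by $1_{e\in M}-1_{\bar e\in M}$ when we cross an edge $e$ with its black endpoint on our left. We regard $h$ as a function on the plane. It is symmetric, and above the axis
\begin{equation}\label{eqn:height}
h(z)=\sum_{\text{loops and arcs }\alpha}\sigma_\alpha 1_{\alpha\text{ encloses }z}.
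\end{equation}
Given $\omega$, the signs $\sigma_\alpha=\pm1$ are independent and uniform.

The black vertices are those of $B_0=2\Z^2$ and $B_1=B_0+1+i$. For a white vertex $w$ and a black neighbor $b$, let $K(w,b)=b-w$. Then $|\det K_H|\le Z(H)$ for every balanced subgraph $H$. Equality holds for $G$, and for any graph obtained from $G$ by deleting the endpoints of some dimers. On such a graph the dimers form a determinantal process with kernel $K(w_e,b_e)K_H^{-1}(b_e,w_{e'})$ \cite{K97}. In the whole plane $K^{-1}(b,w)=\Cp(b-w)$, where $\Cp(-z)=-\Cp(z)$, $\Cp(\bar z)=\overline{\Cp(z)}$, and
\begin{equation}\label{eqn:C}
\Cp(z)=\tfrac1\pi\re\tfrac1z+O(|z|^{-2})\quad\text{or}\quad\Cp(z)=\tfrac i\pi\im\tfrac1z+O(|z|^{-2})
\end{equation}
according as $\re z$ is odd or even \cite{K00}. In these two cases $\Cp(b-w)$ and $K_H^{-1}(b,w)$ are real and imaginary, respectively.

A {\em cut} is a horizontal or vertical path of the dual lattice. Let $e_j=w_jb_j$ be the successive edges that it crosses. Put $\xi_j=1_{e_j\in M}$ for even $j$ and $\xi_j=1_{e_j\notin M}$ for odd $j$. The process $\xi$ is determinantal. Its kernel $P$ is obtained from the kernel above by subtracting each odd row from the same row of the identity.

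Let $P^0$ be the whole-plane version of $P$. The symmetries of $\Cp$ show that $P^0$ is Hermitian, so $0\le P^0\le I$. Its diagonal entries alternate between $\frac14$ and $\frac34$. In the whole plane, the variance of $\xi_1+\dots+\xi_\ell$ is $\sum_{j=1}^{\ell}(\frac14-\sum_{k=1}^{\ell}|\Cp(b_j-w_k)|^2)$. This variance is $O(\log\ell)$ \cite{KOS}. Therefore, along an infinite cut,
\begin{equation}\label{eqn:sumrule}
\sum_k|\Cp(b_j-w_k)|^2=\tfrac14,\qquad\text{or equivalently}\qquad\sum_k|P^0_{jk}|^2=P^0_{jj}.
\end{equation}

The following estimates are of a standard kind, and we include their proofs because $\partial\Omega$ may be rough.

\begin{lemma}\label{lem:coupling}
{\rm (a)} If $d(w)\ge10$, then $|K_G^{-1}(b,w)-\Cp(b-w)|\le C/d(w)$ for all $b$.

{\rm (b)} If two edges are within distance $\ell$ of $\partial\Omega_n$ and at distance $L$ from each other, then the covariance of their indicators is at most $C(\ell/L)^{1/2}$ in absolute value.
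\end{lemma}

\begin{proof}
(a) Let $d=d(w)$ and $F=K_G^{-1}(\cdot,w)$, extended by zero to the root and outside $G$. Since $K^*K$ is the Laplacian, $F-\Cp(\cdot-w)$ is harmonic on $B_1\cap G$. By the maximum principle it is $O(1/d)$ there, so its differences in $B(w,3d/4)$ are $O(d^{-2})$. It is annihilated by $K$, so its differences on $B_0$ satisfy the same bound. Thus $F|_{B_0}$ has oscillation $O(1/d)$ near the circle $|b-w|=d/2$. Away from $w$, the function $F$ is harmonic on the graph $B_0\cap\Pi_n$ with free boundary conditions. Hence its oscillation outside the circle is also $O(1/d)$. It vanishes at the root, and the claim follows.

(b) Under Temperley's bijection \cite{KPW}, $M$ corresponds to a uniform spanning tree on $B_1\cap G$ with wired boundary. The dimer at $w$ is determined by the two branches from the $B_1$-neighbors of $w$ to the boundary. Indeed, either one branch passes through $w$, or the branches and the edge through $w$ separate one $B_0$-neighbor from the root, and that neighbor is matched to $w$. By Wilson's algorithm and Beurling's estimate, the branches for our two edges can be coupled with independent copies except with probability $C(\ell/L)^{1/2}$.
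\end{proof}

\subsection{Deleting vertices}

We need upper bounds for $Z(G-U)$. Let $0<\kappa\le\frac14$, let $R$ be large, and put
\[r=R^{\kappa},\qquad s=R^{1-\kappa}.\]
An {\em interior square} is a square $Q\subset\Omega_n\cap\HH$ of side $R$, at distance at least $10R$ from the axis and from $\partial\Omega_n$.

\begin{defn}
A {\em $k$-defect} in $Q$ is a balanced set $U$ of vertices made of $k$ clusters within distance $10r$ of $Q$ and $k$ clusters within distance $10r$ of $\bar Q$. The clusters have diameter at most $20r$ and are at distance at least $s$ from each other. Each cluster is a pair of vertices of the same color, except that in each half-plane exactly two clusters may instead be single vertices.
\end{defn}

\begin{lemma}\label{lem:defect}
{\rm (a)} If $d(w)\ge20$ and $|b-w|\le d(w)/4$, then $Z(G-\{b,w\})\le n^CZ(G)$.

{\rm (b)} If $k\ge 4$ and $U$ is a $k$-defect, then $Z(G-U)\le C_kR^Cr^{Ck}s^{-2k}Z(G)$, where $C$ depends on neither $k$ nor $\kappa$.
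\end{lemma}

\begin{proof}
We prove (b). Join the two vertices of each pair by one horizontal and one vertical cut, starting and ending at adjacent faces.

Two single vertices $p,p'$ in the same half-plane are joined by four cuts, which we call {\em long}. Choose a row within $s/4$ of $p$ and a column within $s/4$ of $p'$, both at distance at least $s/(100k)$ from $U$. Go vertically from $p$ to the row, along the row to the column, along the column to the height of $p'$, and horizontally to $p'$.

Let $E$ be the set of edges crossed, and change the sign of $K$ on $E$. A cycle in $G-U$ changes sign exactly when it encloses an odd number of vertices of $U$. So the result is a Kasteleyn matrix of $G-U$. Taking a Schur complement gives $Z(G-U)/Z(G)=|\det N|$, where
\[N_{ef}=1_{e=f\in E}-c_eK_G^{-1}(b_e,w_f).\]
The rows of $N$ are indexed by $E$ and the black vertices of $U$, and its columns by $E$ and the white vertices of $U$. Here $c_e=2K(w_e,b_e)$ for an edge and $c_e=1$ for a vertex. Applying $x\le e^{x-1}$ to the squared singular values of any square matrix $N$ gives
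\begin{equation}\label{eqn:hadamard}
|\det N|\le e^{\mathcal{E}(N)/2},\qquad\text{where }\ \mathcal{E}(N)=\sum_{e,f}|N_{ef}|^2-\dim N.
\end{equation}

We estimate $\mathcal{E}(N)$ by Lemma~\ref{lem:coupling}(a) and (\ref{eqn:C}). Every edge has probability $\frac14+O(1/R)$. So by (\ref{eqn:sumrule}), the diagonal block of a cut of length $\ell$ contributes at most $C\ell R^{-1}\log R$. The two perpendicular cuts of a cluster interact by at most $C\log r$, and perpendicular long cuts by at most $C\log R$. The remaining entries contribute $O_k(1)$. To see this, note that any other two cuts are either at distance at least $R$, or at distance at least $c_ks$ with one of them of length at most $s$. Thus
\[\mathcal{E}(N)\le C\log R+Ck\log r+O_k(1).\]

A pair of black vertices, together with its two cuts, indexes two more rows than columns. After a unitary change of these $O(r)$ rows, two of them vanish in all the columns of that cluster. Do the same with the columns for each pair of white vertices. These changes preserve $|\det N|$ and $\mathcal{E}(N)$.

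We have produced at least $4(k-2)$ special rows and columns. Each has squared norm at most $C_kr/s$, and an entry in both a special row and a special column is at most $C_kr/s$. So multiplying all of them by $\sqrt s/r$ increases $\mathcal{E}$ by $O_k(1)$. Now (\ref{eqn:hadamard}) gives
\[|\det N|\le C_k(r/\sqrt s)^{4(k-2)}R^Cr^{Ck},\]
which proves (b). For (a), join $b$ to $w$ by two cuts. The same estimate gives $\mathcal{E}(N)\le C\log n$.
\end{proof}

\subsection{Condensation}

Let $H_t$ be $G$ with the endpoints of the revealed dimers deleted. Given $\mathcal{F}_t$, the rest of $M$ is uniform on $H_t$. The tip of $\alpha$ corresponds to two vertices $p,\bar p$ of $G$, and exactly one of them, say $p$, belongs to $H_t$. Otherwise $H_t$ is symmetric, so its mirror image is $\bar H_t=H_t-p+\bar p$. For vertices common to both graphs, put
\[J_t(b,w)=K_{H_t}^{-1}(b,w)-K_{\bar H_t}^{-1}(b,w).\]

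\begin{lemma}\label{lem:cond}
We have $J_t(b,w)=F(b)\Phi(w)$, where $KF=0$ and $K^T\Phi=0$ away from $\Gamma_t$. Away from $\Gamma_t$, the function $\sigma_\alpha q_t$ increases by $K(w,b)F(b)\Phi(w)$ when we cross $wb$ with $b$ on our left.
\end{lemma}

\begin{proof}
Suppose that $p$ is black; if it is white, transpose the argument. The matrix $L=K_{H_t+\bar p}$ has one more column than rows. Append the unit row supported at $b$, and apply Theorem~\ref{thm:DJ} to this row, the row $w$, and the columns $p,\bar p$. Dividing by $\det L^p\det L^{\bar p}$ gives
\[J_t(b,w)=\pm\frac{\det L^{b}\,\det L_w^{p,\bar p}}{\det L^p\,\det L^{\bar p}},\]
where the sign is a product of a sign depending on $b$ and a sign depending on $w$. This is the factorization. The equations for $F$ and $\Phi$ hold because $J_t$ is a difference of two inverses of $K$.

The loops and arcs not yet reached have symmetric signs. So by (\ref{eqn:height}), $\E[h\mid\mathcal{F}_t]-\sigma_\alpha q_t$ is locally constant off $\Gamma_t$. The probability of $\bar e$ in $H_t$ equals the probability of $e$ in $\bar H_t$, and the last claim follows from the definition of $h$.
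\end{proof}

Note that Lemma~\ref{lem:cond} also holds across the unexplored part of the axis.

\begin{lemma}\label{lem:harmonic}
Fix $\eta>0$. With high probability, for all $t$ and all $z\in\Omega_n$ with $d:=\dist(z,\Gamma_t)\ge n^\eta$, there is $\rho\in[d^{3/4},d/2]$ such that $q_t(z)$ differs from the mean of $q_t$ on $\partial B(z,\rho)$ by at most $C_\eta/\rho$.
\end{lemma}

\begin{proof}
We have $|K_{H_t}^{-1}(b,w)|\le Z(H_t-\{b,w\})/Z(H_t)$, and a given history of length $t$ has probability $Z(H_t)/Z(G)$. Two different histories of length $t$ assign different dimers to some vertex. Summing over histories therefore gives
\[\E\big[1_{b,w\in H_t}|K_{H_t}^{-1}(b,w)|\big]\le Z(G-\{b,w\})/Z(G).\]
Let $\Theta(\rho)=\max_{B(z,\rho)}|F|\cdot\max_{B(z,\rho)}|\Phi|$. By Lemma~\ref{lem:defect}(a) and a union bound, with high probability $\Theta(d/10)\le n^C$ for all $t$ and $z$.

If $\Theta(2d^{3/4})\le d^{-2}$, take $\rho=d^{3/4}$ and use Lemma~\ref{lem:cond}. Otherwise $\Theta$ grows by a factor of at most $n^C$ over at least $c\eta\log n$ scales. So for some $\rho\in[2d^{3/4},d/80]$ we have $\Theta(8\rho)\le C_\eta\Theta(\rho)$. Write $\Theta=\Theta(\rho)$, and rescale $F$ and $\Phi$ to have maximum modulus $1$ on $B(z,\rho)$. Both are then bounded by $C_\eta$ on $B(z,8\rho)$. We may take $F$ real on $B_0$ and imaginary on $B_1$, and $\Phi$ real on $B_0+1$ and imaginary on $B_1+1$.

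Multiply $F$ by the indicator of $B(z,7\rho)$, apply $K$, and invert using $\Cp$. This expresses $F$ as a sum of $O(\rho)$ translates of $\Cp$ centered near $\partial B(z,7\rho)$. By (\ref{eqn:C}) there is a holomorphic function $f$ on $B(z,4\rho)$, bounded by $C_\eta$, such that up to errors $O_\eta(1/\rho)$ we have $F=\re f$ on $B_0$ and $F=i\im f$ on $B_1$. In the same way $\Phi$ gives a holomorphic function $\varphi$.

By Lemma~\ref{lem:cond}, two steps to the right change $\sigma_\alpha q_t/\Theta$ by $-\im(f\varphi)+O_\eta(1/\rho)$, and two steps up change it by $-\re(f\varphi)+O_\eta(1/\rho)$. Hence on $B(z,2\rho)$,
\begin{equation}\label{eqn:primitive}
\sigma_\alpha q_t=\text{const}-\frac\Theta2\im\int f\varphi+O_\eta(\Theta).
\end{equation}
Both $|f|$ and $|\varphi|$ reach $\frac12$ in $B(z,\rho)$, and a product of nonzero holomorphic functions is nonzero. So by Montel's theorem, $\im\int f\varphi$ has oscillation at least $c_\eta\rho$ on $B(z,\rho)$. Since $0\le q_t\le1$, this forces $\Theta\le C_\eta/\rho$. Then (\ref{eqn:primitive}) says that $q_t$ is within $C_\eta/\rho$ of a harmonic function.
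\end{proof}

\subsection{Counting the arcs over a point}

\begin{lemma}\label{lem:depth}
There are absolute constants $c,\beta_0>0$ such that the following hold for each $x\in(a_-,a_+)$ and large $n$.

{\rm (a)} For $1\le\ell\le n/2$, the probability that fewer than $c\log(n/\ell)$ arcs cover $[nx-\ell,nx+\ell]$ is at most $C_x/\log(n/\ell)$.

{\rm (b)} With high probability, every face within distance $n^{\beta_0}$ of $nx$ is under at least $c\log n$ arcs.
\end{lemma}

\begin{proof}
(a) Use the cut that crosses the edges from $j$ to $j+i$. Fix $\delta>0$ with $[x-2\delta,x+2\delta]\subset(a_-,a_+)$, and let $f:\Z\to[0,1]$ be supported within $2\delta n$ of $nx$. Let $\Delta_\alpha f$ be the difference of the values of $f$ at the two ends of $\alpha$, and put
\[\mathcal{V}(f)=\sum_{\text{arcs }\alpha}(\Delta_\alpha f)^2,\qquad\mathcal{D}(f)=\frac12\sum_{j,k}(f_j-f_k)^2|P^0_{jk}|^2.\]
We claim that
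\begin{equation}\label{eqn:V}
\E\mathcal{V}(f)\le4\mathcal{D}(f)+C_x,\qquad\text{and}\qquad\E e^{-\mathcal{V}(f)}\le C_xe^{-\mathcal{D}(f)/4}\ \text{ if $f$ is unimodal.}
\end{equation}

First, in the quadratic expressions below, replacing $P$ by $P^0$ costs $O_x(1)$. By Lemma~\ref{lem:coupling}(a), the entries of $S=P-P^0$ are $O(1/n)$, so only the cross terms between $S$ and $P^0$ need care. The function $K_G^{-1}-\Cp$ is harmonic on each sublattice in each variable. Therefore $S_{jk}=S_{jk'}+O(|j-k|/n^2)$, where $k'\in\{j,j+1\}$ has the parity of $k$. The second term contributes $O(1)$ by (\ref{eqn:C}). For each parity of $k$, the first contributes $O(1)$ by the Cauchy-Schwarz inequality, since $\|P^0\|\le1$.

Next, (\ref{eqn:height}) gives
\[\sum_jf_j\xi_j=\text{const}+\frac12\sum_{\text{nodes }j}(-1)^jf_j\pm\frac12\sum_\alpha\sigma_\alpha\Delta_\alpha f.\]
The variance of the left side is $\sum f_j^2P_{jj}-\sum f_jf_kP_{jk}P_{kj}$, which is $\mathcal{D}(f)+O_x(1)$ by (\ref{eqn:sumrule}). Its conditional variance given $\omega$ is $\mathcal{V}(f)/4$. This proves the first bound.

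Consecutive nodes have opposite parity. So for unimodal $f$ the middle term lies in $[-\frac12,\frac12]$, and averaging over the signs gives $|\E e^{i\sum f_j\xi_j}|\ge\frac12\E e^{-\mathcal{V}(f)}$. On the other hand, $\E e^{i\sum f_j\xi_j}=\det N$ for $N=I+\zeta^{1/2}P\zeta^{1/2}$, where $\zeta$ is diagonal with $\zeta_j=e^{if_j}-1$. Since $2\re\zeta_j=-|\zeta_j|^2$,
\[\mathcal{E}(N)=-\sum_j|\zeta_j|^2P_{jj}+\sum_{j,k}|\zeta_j||\zeta_k||P_{jk}|^2=-\mathcal{D}(|\zeta|)+O_x(1).\]
As $\mathcal{D}(|\zeta|)\ge\mathcal{D}(f)/2$, the second bound follows from (\ref{eqn:hadamard}).

We may assume $\ell\le\delta n/4$. Let $f^-$ rise linearly from $0$ to $1$ on $[nx-2\delta n,nx-\delta n]$, stay equal to $1$ until $nx-2\ell$, and fall linearly to $0$ at $nx-\ell$. Let $f^+$ be its reflection about $nx$. By (\ref{eqn:C}), $\mathcal{D}(f^-)\ge c\log(n/\ell)-C_x$. Also $\mathcal{D}(f^-+f^+)\le C$, because $f^-+f^+$ is a difference of two dilates of a fixed trapezoid. If $\Delta_\alpha f^-\Delta_\alpha f^+\ne0$, then $\alpha$ covers $[nx-\ell,nx+\ell]$. So the number of such arcs is at least
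\[\tfrac12\big(\mathcal{V}(f^-)-\mathcal{V}(f^-+f^+)\big).\]
Part (a) now follows from (\ref{eqn:V}) and Markov's inequality.

(b) Consider a cut of length $\ell\le n^{1/3}$ within $n^{1/3}$ of $nx$. On it, $P-P^0$ has trace norm $o(1)$. Let $\lambda$ run over the eigenvalues of $P^0$ on the cut. Then $\sum\lambda=\ell/2+O(1)$ and $\sum\lambda(1-\lambda)\le C\log(2\ell)$, so
\[\E e^{\pm\sum\xi_j}=\det\big(I+(e^{\pm1}-1)P\big)\le C\prod_\lambda e^{\pm\lambda+\lambda(1-\lambda)}\le C\ell^Ce^{\pm\ell/2}.\]
The increment $\Delta h$ along the cut is the difference of two such sums, one for the cut and one for its mirror image. If $\nu$ arcs separate the ends of the cut, then (\ref{eqn:height}) and the Cauchy-Schwarz inequality give
\[\E\cosh(\tfrac12)^\nu\le\E e^{\Delta h/2}\le C\ell^C.\]
Every face within $n^{\beta_0}$ of $nx$ is joined by two cuts to the face above $nx$. For small $\beta_0$, a union bound shows that with high probability none of these cuts has $\nu\ge\frac c4\log n$. Combine this with (a) for $\ell=1$, and decrease $c$.
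\end{proof}

\subsection{The rest of the arc avoids the explored set}

From now on $R=n^\beta$ with $\beta=\min(\beta_0/2,1/100)$, and $y=100R$. Let $\alpha_t$ be the part of $\alpha$ not yet traced at time $t$. Let $\Xi_t(x)$ be the probability that Brownian motion from $nx$ first hits $\Gamma_t$ within distance $2r$ of $\alpha_t\cup\bar\alpha_t$. This is a function of $M$.

\begin{lemma}\label{lem:avoid}
If $\kappa$ is small enough, then $\int_{a_-}^{a_+}\E\max_t\Xi_t(x)\,dx\to0$.
\end{lemma}

\begin{proof}
There are three cases, according to the position of the hitting point.

\medskip\noindent{\bf Case 1.} The hitting point is within distance $y$ of the axis.

For real $p$ let $I_p=\{p\}\times[-y,y]$, and let $\Lambda_t$ be the set of $p$ for which $I_p$ meets $\Gamma_t$. Let $\Lambda$ be the $y$-neighborhood of $\bigcup_t\Lambda_t$. It lies within $o(n)$ of $[na_-,na_+]$. Every point of $\Gamma_t$ touches a face that is under fewer than $m$ arcs. So $\E|\Lambda|=o(n)$ by Lemma~\ref{lem:depth}(b). Let $\theta(x)$ be the Hardy-Littlewood maximal function of $1_\Lambda$ at $nx$. By the maximal inequality, $\int_{a_-}^{a_+}\E\sqrt{\theta(x)}\,dx\to0$. It therefore suffices to bound the probability of Case 1 by $C\sqrt{\theta(x)}$.

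We may assume $nx\notin\Lambda_t$. Let $(p_-,p_+)$ be the component of $\R\setminus\Lambda_t$ containing $nx$, and let $S$ be the union of the segments $I_p$ with $p\notin(p_-,p_+)$. In Case 1 the Brownian motion reaches $S$ no later than $\Gamma_t$, say on $I_p$.

We claim that $p\in\Lambda_t$. If not, the Brownian path, the segment $I_p$ and the mirror image of the path form a closed curve disjoint from $\Gamma_t$. This curve winds once around $I_{p_+}$ or $I_{p_-}$, and it does not wind around $\partial\Omega_n$. That contradicts the connectedness of $\Gamma_t$.

From $I_p$, Brownian motion has probability at least $c$ of first hitting $\R\setminus(p_-,p_+)$ within distance $y$ of $p$, and hence in $\Lambda$. The hitting density of these two rays from $nx$, at $p>p_+$, is at most
\[\frac{\sqrt{p_+-nx}}{(p-nx)\sqrt{p-p_+}},\]
and similarly for $p<p_-$. Integrating over $\Lambda$, separately on each dyadic range of $|p-nx|$, gives $C\sqrt{\theta(x)}$.

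\medskip\noindent{\bf Case 2.} The hitting point is within distance $y$ of $\partial\Omega_n$.

Let $\mu$ be the law of the first point $z$ with $d(z)=y$ on a Brownian path from $nx$. This measure is not random. Except with probability $Cy^{-1/2}$, the path then leaves $\Omega_n$ before traveling a distance $y^2/2$. So it suffices to bound the $\mu$-measure of the $y^2$-neighborhood of $\alpha\cup\bar\alpha$, uniformly over all arcs $\alpha$. If $z$ is in this neighborhood, then $z+p$ is under $\alpha$ for some $p\in\Z^2$ with $|p|\le2y^2$. By (\ref{eqn:height}),
\[\E\sum_\alpha\mu\{z:z+p\text{ is under }\alpha\}^2\le\operatorname{Var}\int h(z+p)\,d\mu(z).\]
Each $h(z+p)$ is a signed sum of $O(y^2)$ edge indicators, all within $O(y^2)$ of $z$ or $\bar z$. By Beurling's estimate, a disc of radius $\sqrt n$ has $\mu$-measure at most $C_xn^{-1/4}$. So Lemma~\ref{lem:coupling}(b) bounds the variance by $C_xy^5n^{-1/4}$. Taking square roots and summing over $p$ gives $C_xy^{13/2}n^{-1/8}$, which tends to $0$.

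\medskip\noindent{\bf Case 3.} The hitting point is in neither of these regions.

By symmetry we may assume that it lies in an interior square $Q$ of a fixed grid of mesh $R$. Divide $Q$ into {\em cells} of side between $r/2$ and $r$. A cell is {\em pinched} at time $t$ if it contains a point of $\Gamma_t$ within $2r$ of $\alpha_t$. Cells are {\em separated} if their mutual distances are at least $2s$. Fix an even integer $k\ge 4$. We will turn pinched cells into a $k$-defect by the classical device of exchanging labels along paths.

Delete an upper edge $wb$ from a path of $\omega$, and exchange the labels on one side of it. If that side contains $b$, the vertices $w$ and $\bar b$ become uncovered. Otherwise $b$ and $\bar w$ do. We use this in two ways.
\begin{itemize}
\item[(i)] Delete an even number of upper edges from a path, and exchange the labels between the first and second, between the third and fourth, and so on. The uncovered vertices above the axis alternate in color along the path. Omitting the first and last edges reverses all the remaining colors.
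\item[(ii)] Delete one upper edge from an arc, and exchange the labels from there to either node. The uncovered vertex above the axis can be given either color.
\end{itemize}

Suppose we have $k^3$ separated cells, all pinched at time $t$. Within $5r$ of each, choose an upper edge of $\Gamma_t$ and an upper edge of $\alpha_t$ that does not contain the tip. If the edges of $\Gamma_t$ lie on more than $k$ arcs, keep $k$ cells whose edges lie on distinct arcs other than $\alpha$. Apply (i) to $\alpha_t$ and (ii) to these arcs, matching the colors in each cell. Otherwise at least $k^2$ of the edges of $\Gamma_t$ lie on one path. By the Erd\H{o}s-Szekeres theorem, $k$ of their cells occur along $\alpha_t$ in the same order as along this path, or in the opposite order. Apply (i) to both paths, omitting the first and last edges on $\alpha_t$ if this is needed to match the colors.

In either case we obtain a dimer configuration of $G-U$ for a $k$-defect $U$. Call a set of $k$ separated cells a {\em chain} if such an operation is possible on it. This notion does not involve $t$. Given $U$ and the deleted edges, the operation can be undone, since the exchanged segments are those that end at a vertex uncovered below the axis. So by Lemma~\ref{lem:defect}(b), the expected number of chains in all the squares together is at most
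\[C_kn^2(R^2r^2)^kR^Cr^{Ck}s^{-2k}=C_kn^2R^{C+(C+4)\kappa k}.\]
Choose $\kappa\le1/(8C+32)$, and then $k$ large. With high probability there are at most $R^{k/4}$ chains.

Assume this bound. Start a Brownian motion on the boundary of the concentric square $3Q$, and let $\pi_Q$ be the probability that it first hits $\Gamma_t$ in a pinched cell of $Q$. By Beurling's estimate, the hitting point lies in a given cell with probability at most $C(r/R)^{1/2}$, and within $3s$ of that cell with probability at most $C(s/R)^{1/2}$. Take $k^3$ independent samples. If all land in pinched cells, then either two of these cells are not separated or $k$ of them form a chain. Hence
\[\pi_Q^{k^3}\le C_k(s/R)^{1/2}+C_kR^{k/4}(r/R)^{k/2}=o(1),\]
uniformly in $t$, $Q$ and the starting point.

Finally, whenever Brownian motion reaches $3Q$ for a square $Q$ meeting $\Gamma_t$, it has probability at least $c$ of hitting $\Gamma_t$ before moving a distance $10R$. So the expected number of such squares that it reaches is bounded, and the probability of Case 3 is $o(1)$.
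\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:partner}]
Assume the conclusion of Lemma~\ref{lem:harmonic}, with $n^\eta=\sqrt r$. Run a Brownian motion from $nx$. Observe it at its successive exits from the discs given by that lemma, until the observed point $z$ is within $2\sqrt r$ of $\Gamma_t$.

A step of radius $\rho$ at distance $d$ from $\Gamma_t$ takes expected time $\rho^2/2$. It changes the expectation of $q_t$ by at most $C/\rho\le C\rho^2d^{-9/4}$. Since $\Gamma_t$ is connected, the expected time spent within distance $2^j$ of it, before hitting it, is $O(4^j)$. Summing over $j$, we see that $q_t(nx)$ differs from the expectation of $q_t(z)$ by $O(r^{-1/8})$.

Now continue the Brownian motion until it hits $\Gamma_t$. Except with probability $O(r^{-1/4})$, it stays within distance $r$ of $z$. Suppose that it does, and that the hitting point is farther than $2r$ from $\alpha_t\cup\bar\alpha_t$. The region under $\alpha$ is unexplored and lies to the right of $\alpha$. So $z$ is under $\alpha$ exactly when the hit is of the kind counted by $u_t$. Therefore
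\[|q_t(nx)-u_t(nx)|\le O(r^{-1/8})+\E\big[\max_{t'}\Xi_{t'}(x)\mid\mathcal{F}_t\big].\]
Lemma~\ref{lem:avoid} and Doob's inequality complete the proof.
\end{proof}

\section{Convergence to the arc loop ensemble}\label{sec:three}

We rescale by $1/n$ and argue by induction on the generation $m$. It suffices to identify the limit along a subsequence of any given sequence. So by Theorem~\ref{thm:partner} we may assume that $\E\max_t|q_t(x)-u_t(x)|\to0$ for almost every $x$. Call such points {\em regular}.

Let $D_n$ be the pocket of the arc of generation $m-1$ that covers a fixed rational point. If $m=1$, let it be the upper half of $n^{-1}\Omega_n$. By the induction hypothesis, $\partial D_n$ converges uniformly to the boundary of a Jordan domain $D$. Let $\gamma_n$ be the route of the exploration in $D_n$, which passes through the arcs of generation $m$ in that pocket.

Map $D_n$ conformally onto $\HH$ so that the base goes to $[0,\infty]$. By Rad\'o's theorem, these maps can be normalized so that their inverses converge uniformly. We work in these coordinates, and we use the same letter for a point of the base and for its image.

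\subsection{The driving function}

Let $g$ be the Loewner map of the traced part of $\gamma_n$, let $\tau$ be the capacity time, and let $W$ be the image of the tip. Let $v$ be the image of the rightmost point of the trace on the base, taken on its right side. Put $Y=\sigma_\alpha\sqrt{v-W}$ while an arc $\alpha$ is traced, and $Y=0$ between arcs. Along the curve, $Y$ is continuous and $v$ is continuous and strictly increasing. We use $v$ as the clock.

For a point $x>0$ not yet passed, let $X_v(x)=g(x)-v$. Loewner's equation gives the first two formulas in
\begin{equation}\label{eqn:loewner}
d\tau=\tfrac12Y^2\,dv,\qquad\partial_vX=-\frac{X}{X+Y^2},\qquad u_t(x)=\frac2\pi\arctan\frac{|Y|}{\sqrt{X(x)}}.
\end{equation}
The third follows by applying $\sqrt{g-v}$, which maps the unexplored domain and its mirror image onto a half-plane. One step of the exploration changes $(v,Y)$ by $o(1)$ while these quantities stay bounded, by Beurling's estimate.

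\begin{lemma}\label{lem:driving}
The process $(Y_v)$ converges in law to $(B_{v/2})$, where $B$ is a standard Brownian motion independent of the limit of everything explored before $\gamma_n$. Consequently, the driving function of $\gamma_n$ converges to that of $\mathrm{SLE}_4(-1)$.
\end{lemma}

\begin{proof}
{\bf Step 1. Two martingales.} Consider the sign of the arc of $\gamma_n$ that covers $x$, taken to be $0$ if there is none. Its conditional expectation is a bounded martingale. Until $x$ is passed, this martingale equals $\sigma_\alpha q_t(x)$ during an arc and $0$ between arcs. So for regular $x$ it is uniformly close to $\frac2\pi\arctan(Y/\sqrt X)$.

Stop when $v+|Y|$ reaches a constant $L$. For large $x$, (\ref{eqn:loewner}) gives $X=x-v+O_L(1/x)$, and hence
\[\sqrt x\arctan\frac{Y}{\sqrt X}=Y-\frac1{3x}\Big(Y^3-\frac32Yv\Big)+O_L(x^{-2}).\]
Use two regular points whose ratio is close to $2$, and let them tend to infinity slowly with $n$. We find that $Y$ and $Y^3-\frac32Yv$ differ from martingales by errors whose suprema tend to $0$ in $L^2$.

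\medskip\noindent{\bf Step 2. Subsequential limits.} Parametrize by $v$ plus the quadratic variation of the first martingale. Its jumps tend to $0$, so in this clock $(v,Y)$ is tight with continuous limits. Let $L\to\infty$. In any limit, $Y$ and $Y^3-\frac32Yv$ are local martingales, in a filtration that contains the earlier exploration at time $0$. It\^o's formula gives $Y(2\,d\langle Y\rangle-dv)=0$. Since $d\langle Y\rangle$ does not charge $\{Y=0\}$,
\[v=2\langle Y\rangle+A,\qquad\text{where }A_v=\int_0^v1_{Y=0}\,dv'.\]
In particular the convergence also holds in the clock $v$. It remains to show that $A=0$, which means that the limit does not slide along the base.

\medskip\noindent{\bf Step 3. No sliding.} Define $X$ in the limit by (\ref{eqn:loewner}), and let $v_x\in[x,\infty]$ be the time at which $X(x)$ reaches $0$. If $v_x$ is finite then $Y_{v_x}=0$, since otherwise $\log X$ would stay bounded.

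Let $x<x'$ be regular, and let $\eps,\delta>0$. In the discrete process, wait until $X(x)\le\delta$, and then stop as soon as $x$ is passed or $u_t(x)\ge1-\eps$. By Lemma~\ref{lem:depth}(b), with high probability each step up to then changes $u_t(x)$ by $o(1)$. While $u_t(x)\le1-\eps/2$, (\ref{eqn:loewner}) shows that $X(x)$ decreases at rate at least $c_\eps$. So the stopping time tends to $v_x$ as $n\to\infty$ and then $\delta\to0$.

On the event $v_x<v_{x'}$, the point $x'$ has not been passed at this time, and $u_t(x')\to0$ because $Y_{v_x}=0$. There are two possibilities. Either $x$ has been passed, or with conditional probability at least $1-\eps-o(1)$ the current arc covers $x$ but not $x'$. In both cases no arc of generation $m$ covers both points. By Lemma~\ref{lem:depth}(a), it follows that $\Pr(v_x<v_{x'})\to0$ as $x'\downarrow x$. By Fubini's theorem, almost surely the function $x\mapsto A_{v_x}$ is constant on a right neighborhood of almost every point.

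By (\ref{eqn:loewner}), the difference $X(x')-X(x)$ is nonincreasing in time, and $dX\le-dA$. Hence $A_{v_x}\le x$ and $0\le A_{v_{x'}}-A_{v_x}\le x'-x$. So $x\mapsto A_{v_x}$ is Lipschitz with derivative zero almost everywhere, and it vanishes identically. Since $v_x\ge x$, we get $A=0$. L\'evy's theorem now identifies $Y$.

Finally, $\tau=\frac12\int Y^2dv$ is strictly increasing and unbounded in the limit, so the convergence holds in capacity time. It\^o's formula for $W=v-Y^2$ gives
\[dW=2\,d\widetilde B_\tau-\frac{d\tau}{W-v},\qquad dv=\frac{2\,d\tau}{v-W}\]
for a standard Brownian motion $\widetilde B$. These are the equations of $\mathrm{SLE}_4(-1)$.
\end{proof}

\subsection{Convergence of the curves}

By reflection, everything above also applies to the exploration from right to left, since the position of the root played no role. Pass to a coupling in which the driving functions of $\gamma_n$ and of its reversal converge almost surely, to those of two $\mathrm{SLE}_4(-1)$ curves $\gamma$ and $\gamma'$. Let $\tau_x$ be the time at which $\gamma$ completes its excursion over $x$. We first show that the discrete arcs end where the excursions do.

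\begin{lemma}\label{lem:end}
Let $x<x'$ be regular points of the base. Let $T$ be the first time at which $u_t(x)\ge1-\eps$, and let $\alpha$ be the arc being traced then. As $n\to\infty$ and then $\eps\to0$, the capacity time of $T$ tends to $\tau_x$ from below, and the following hold with high probability.

{\rm (a)} The arc $\alpha$ covers $x$, and $u_t(x)\ge1-\sqrt\eps$ from time $T$ until $\alpha$ ends.

{\rm (b)} If $\tau_{x'}>\tau_x$, then $\alpha$ does not cover $x'$, and it ends before capacity time $\tau_{x'}$.
\end{lemma}

\begin{proof}
For $\gamma$, the quantity $u(x)$ is continuous and less than $1$ before $\tau_x$. It tends to $1$ as the pocket closes. This gives the claim about $T$. The conditional probability that $\alpha$ fails to cover $x$ is a nonnegative martingale, and it is at most $\eps+o(1)$ at time $T$. So (a) follows from Doob's inequality and the regularity of $x$.

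If $\tau_{x'}>\tau_x$, then $u_T(x')\to0$ by (\ref{eqn:loewner}). The same argument shows that $\alpha$ does not cover $x'$, and that $u_t(x')\le\frac12$ until $\alpha$ ends. For $\gamma$, however, $u(x')$ exceeds $\frac34$ shortly before $\tau_{x'}$. This proves (b).
\end{proof}

To pass from driving functions to curves, we use a special case of a theorem of Sheffield and Sun.

\begin{thm}\cite[Theorem 1.2]{ShSun}\label{thm:ShSun}
Let $\Psi\subset\HH$ be countable and dense. Let $\gamma_n$ be simple curves between two fixed boundary points, otherwise contained in $\HH$. Let $\gamma$ and $\gamma'$ be simple curves in $\overline{\HH}$ between these points, in the forward and backward directions, with continuous driving functions. Suppose that all these curves avoid $\Psi$. Suppose also that, seen from each $z\in\Psi$, the total radial capacity of $\gamma_n$ converges to that of $\gamma$ and the radial driving functions converge uniformly, and likewise for the reversals of $\gamma_n$ and $\gamma'$. Then $\gamma_n\to\gamma$ uniformly up to parametrization, in the spherical metric.
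\end{thm}

Here a radial driving function is held constant after its terminal time. To apply the theorem, we push the parts of $\gamma_n$ that lie on the base slightly into the domain. For each $n$ there are finitely many configurations, so this can be done without affecting any of the limits above.

\begin{lemma}\label{lem:curves}
The curves $\gamma_n$ converge uniformly to $\gamma$ in probability, and the collection of arcs of $\gamma_n$ converges to the collection of excursions of $\gamma$.
\end{lemma}

\begin{proof}
Fix $z\in\HH$. The radial capacity and driving function seen from $z$ are explicit continuous functions of $g(z)$, $g'(z)$ and $W$. So they converge up to any finite time before $z$ is cut off. At such a time, let $\psi$ map the remaining domain onto the unit disc, with $\psi(z)=0$. It suffices to choose the time so that the image of the rest of $\gamma_n$ is small with high probability, because a small hull has small capacity and a nearly constant driving function.

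\medskip\noindent{\bf Case 1.} The point $z$ lies in a pocket of $\gamma$.

Choose a regular point $x$ on the base of that pocket, close to its right end. Use the time $T$ and the arc $\alpha$ of Lemma~\ref{lem:end}. The distance $\rho$ from $\psi(x)$ to the image of the tip is small when $x$ is close to the end and $\eps$ is small. Let $\Delta$ be the disc of radius $2\rho$ about the image of the tip.

Suppose that the image of the rest of $\alpha$ reaches $\partial\Delta$. At that moment it divides the part of $\Delta$ in the unit disc into two pieces, and $\psi(x)$ is on its left. With probability at least $c$, a Brownian motion from $\psi(x)$, reflected on the base, is absorbed before leaving $\Delta$. Any such absorption is on a part of the boundary not counted by $u_t$. Thus $u_t(x)\le1-c$, contrary to Lemma~\ref{lem:end}(a). So with high probability $\alpha$ stays in $\Delta$ until it ends. It then separates the rest of $\gamma_n$ from $z$, so the rest lies in $\Delta$ as well.

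\medskip\noindent{\bf Case 2.} The point $z$ is never cut off.

Choose a regular point $x$ close to the right end of the base of $D$. By Lemma~\ref{lem:end}, at a large fixed capacity time $\gamma_n$ has passed $x$ with high probability. The rest of $\gamma_n$ is then traced by the reversed exploration before that exploration passes $x$. By Lemma~\ref{lem:end} for the reversal, this happens at a small capacity time. The reversed driving functions converge, so the rest of $\gamma_n$ has small diameter in $D_n$. By Beurling's estimate, its image under $\psi$ is small too.

\medskip
The same arguments apply to the reversal. Along a subsequence all these limits hold almost surely for $z\in\Psi$, and Theorem~\ref{thm:ShSun} gives $\gamma_n\to\gamma$.

Now fix an excursion of $\gamma$. Any compact part of its interior is away from the base, so it is approximated by a part of a single arc of $\gamma_n$. By Lemma~\ref{lem:end}, in both directions, the endpoints of this arc converge to those of the excursion. Since $\gamma$ is simple, the arc converges uniformly to the excursion. Finally, after finitely many excursions are removed, the remaining pieces of $\gamma$ are as small as we wish. The same is then true of all the other arcs of $\gamma_n$.
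\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{proof}
Assume that the arcs of generation less than $m$ converge jointly in law. Apply Lemmas~\ref{lem:driving} and~\ref{lem:curves} to finitely many pockets of generation $m-1$, in the order in which they are explored. The arcs of generation $m$ in these pockets converge to the excursions of conditionally independent $\mathrm{SLE}_4(-1)$ curves. With enough rational points, these pockets include all those of diameter greater than $\eps$, with probability as close to $1$ as we wish. An arc has diameter at most that of any arc over it, so the other pockets contain only small arcs. This completes the induction.

By the local finiteness of the ALE, for large $m$ all its arcs of generation $m$ have diameter less than $\eps/2$, with probability close to $1$. For large $n$, the discrete arcs of generation $m$, and hence those of all later generations, then have diameter less than $\eps$. The theorem follows.
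\end{proof}

\subsection{Proof of Corollary~\ref{cor:plane}}

\begin{proof}
We first recall why the boundary has little effect far inside a Temperleyan graph. Fix $\rho>0$. The whole-plane dimer model corresponds to the uniform spanning tree on $B_1$ and its dual tree on $B_0$. For large $\rho'$, with probability close to $1$ uniformly in $n$, any two vertices of $B(0,2\rho n)$ in the same tree are joined by that tree inside $B(0,\rho'n/2)$ \cite{BM}. On this event, the tree edges in $B(0,\rho'n)$ determine the dimers in $B(0,\rho n)$. Indeed, one of the two edges through a white vertex $w$ closes a cycle in its own tree, and $w$ is matched to the neighbor enclosed by that cycle.

Suppose that $\Omega\supset B(0,L)$, with $L$ much larger than $\rho'$. The wired tree of $G_n$ is stochastically dominated by the whole-plane tree \cite{BLPS}. In $B(0,\rho'n)$ their edge probabilities differ by $O((Ln)^{-2})$, by the proof of Lemma~\ref{lem:coupling}(a). So the trees can be coupled to agree there except with probability $O((\rho'/L)^2)$. Hence, for large $L$, the two dimer configurations agree in $B(0,\rho n)$ with probability close to $1$.

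Now sample the ALE of $\HH$, starting with an $\mathrm{SLE}_4(-1;-1)$ from a point $L'>0$ to $\infty$. By scale invariance we can choose $\rho$ so that, with probability close to $1$, some arc inside $B(0,\rho/2)$ has $B(0,2/\eps)$ under it. Let $\Omega$ be the region under the excursion of the first curve that covers $0$. For large $L'$, it contains $B(0,L)$ with probability close to $1$. Given $\Omega$, the arcs inside it form $\mathrm{ALE}(\Omega\cap\HH)$. Apply Theorem~\ref{thm:main} to $\Omega$, and use the coupling above to replace $G_n$ by the whole plane in $B(0,\rho n)$.
\end{proof}

\begin{thebibliography}{BLPS01}

\bibitem[AS18]{AS} J. Aru and A. Sep\'ulveda. Two-valued local sets of the 2D Gaussian free field: connectivity, labels, and induced metrics. {\em Electron. J. Probab.} 23, 2018.

\bibitem[ASW19]{ASW} J. Aru, A. Sep\'ulveda and W. Werner. On bounded-type thin local sets of the two-dimensional Gaussian free field. {\em J. Inst. Math. Jussieu} 18, 2019.

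\bibitem[BC21]{BC} M. Basok and D. Chelkak. Tau-functions \`a la Dub\'edat and probabilities of cylindrical events for double-dimers and CLE(4). {\em J. Eur. Math. Soc.} 23, 2021.

\bibitem[BLPS01]{BLPS} I. Benjamini, R. Lyons, Y. Peres and O. Schramm. Uniform spanning forests. {\em Ann. Probab.} 29, 2001.

\bibitem[BLQ23]{BLQ} N. Berestycki, M. Lis and W. Qian. Free boundary dimers: random walk representation and scaling limit. {\em Probab. Theory Related Fields} 186, 2023. arXiv:2102.12873.

\bibitem[BM11]{BM} M. Barlow and R. Masson. Spectral dimension and random walks on the two dimensional uniform spanning tree. {\em Comm. Math. Phys.} 305, 2011.

\bibitem[Dub19]{Dub} J. Dub\'edat. Double dimers, conformal loop ensembles and isomonodromic deformations. {\em J. Eur. Math. Soc.} 21, 2019.

\bibitem[Jen21]{Jenne} H. Jenne. Combinatorics of the double-dimer model. {\em Adv. Math.} 392, 2021.

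\bibitem[Ken97]{K97} R. Kenyon. Local statistics of lattice dimers. {\em Ann. Inst. H. Poincar\'e Probab. Statist.} 33, 1997.

\bibitem[Ken00]{K00} R. Kenyon. Conformal invariance of domino tiling. {\em Ann. Probab.} 28, 2000.

\bibitem[Ken14]{K14} R. Kenyon. Conformal invariance of loops in the double-dimer model. {\em Comm. Math. Phys.} 326, 2014.

\bibitem[KOS06]{KOS} R. Kenyon, A. Okounkov and S. Sheffield. Dimers and amoebae. {\em Ann. of Math.} 163, 2006.

\bibitem[KPW00]{KPW} R. Kenyon, J. Propp and D. Wilson. Trees and matchings. {\em Electron. J. Combin.} 7, 2000.

\bibitem[Kuo04]{Kuo} E. Kuo. Applications of graphical condensation for enumerating matchings and tilings. {\em Theoret. Comput. Sci.} 319, 2004.

\bibitem[KW11]{KW} R. Kenyon and D. Wilson. Boundary partitions in trees and dimers. {\em Trans. Amer. Math. Soc.} 363, 2011.

\bibitem[Law05]{Lawler} G. Lawler. {\em Conformally Invariant Processes in the Plane}. American Mathematical Society, 2005.

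\bibitem[Li26]{Li} Z. Li. Double-dimer loops in the biased Aztec diamond converge to a diffeomorphic image of nested $\mathrm{CLE}_4$. arXiv:2611.31210, 2026.

\bibitem[LRR24]{LRR} M. Lis, L. Rey and K. Ryan. Conformally invariant boundary arcs in double dimers. Preprint, 2024.

\bibitem[LSW04]{LSW} G. Lawler, O. Schramm and W. Werner. Conformal invariance of planar loop-erased random walks and uniform spanning trees. {\em Ann. Probab.} 32, 2004.

\bibitem[Ope26]{OAI} OpenAI. The curve scaling limit of half-plane double dimers. Preprint, github.com/openai/math, 2026.

\bibitem[QW18]{QW} W. Qian and W. Werner. Coupling the Gaussian free fields with free and with zero boundary conditions via common level lines. {\em Comm. Math. Phys.} 361, 2018.

\bibitem[Rus18]{Rus} M. Russkikh. Dimers in piecewise Temperleyan domains. {\em Comm. Math. Phys.} 359, 2018.

\bibitem[SS05]{SS} O. Schramm and S. Sheffield. Harmonic explorer and its convergence to $\mathrm{SLE}_4$. {\em Ann. Probab.} 33, 2005.

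\bibitem[SS12]{ShSun} S. Sheffield and N. Sun. Strong path convergence from Loewner driving function convergence. {\em Ann. Probab.} 40, 2012.

\bibitem[WW17]{WW} M. Wang and H. Wu. Level lines of Gaussian free field I: zero-boundary GFF. {\em Stochastic Process. Appl.} 127, 2017.

\end{thebibliography}

\end{document}
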